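\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\clsp}{\overline{span}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\NT}{\mathcal{NT}}
\newcommand{\VV}{\mathbf V}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{assump}[thm]{Standing assumptions}
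\newtheorem{rem}[thm]{Remark}

\title[Quasidiagonality for product systems and amenable groups]{Quasidiagonality of stably finite $C^*$-algebras associated with product systems and amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the crossed product of an AF algebra by a countable amenable group is quasidiagonal if and only if it is stably finite. The same holds for Fell bundles with AF unit fiber. No simplicity, freeness or faithful trace is assumed. This answers the question of Blackadar and Kirchberg affirmatively for all gauge-invariant quotients of Nica-Toeplitz algebras with AF coefficients over right LCM subsemigroups of amenable groups, and in particular for all higher-rank graph algebras. For $\Z^2$ we obtain an explicit criterion. It settles the quasidiagonal form of Voiculescu's problem on two commuting homeomorphisms for zero-dimensional spaces, and it decides quasidiagonality for every row-finite $2$-graph without sources.
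\end{abstract}

\maketitle

\section*{Introduction}

Fowler's Nica-Toeplitz algebras of product systems \cite{Fow}, together with their gauge-invariant quotients, include Cuntz-Pimsner algebras, crossed products and higher-rank graph algebras. The uniqueness theorems of Kwa\'sniewski and Larsen \cite{KL} give criteria, over right LCM semigroups, for a representation of a Nica-Toeplitz algebra to be faithful. They rest on the structure of the core and on amenability. Nuclearity and exactness have been studied by similar means, see \cite{KP}. Here we ask when one of these algebras has faithful \emph{approximate} representations by matrices, that is, when it is quasidiagonal. Stable finiteness is necessary. Blackadar and Kirchberg \cite{BK} asked whether it is sufficient for every separable nuclear $C^*$-algebra.

In rank one the answer is positive. This was proved by Pimsner for a homeomorphism of a compact metrizable space \cite{Pim}, by N.~Brown for an automorphism of an AF algebra \cite{NB}, and by Schafhauser for a $C^*$-correspondence over an AF algebra \cite{Sch1}. Voiculescu \cite{Voi} asked for an analogue of Pimsner's theorem for $\Z^2$. For larger amenable groups the results known to us rely on a faithful trace. This is so for Lin's theorem on finitely generated abelian groups \cite{Lin}, for the theorem of Ozawa, R{\o}rdam and Sato \cite{ORS}, and for that of Tikuisis, White and Winter \cite{TWW}, from which Clark, an Huef and Sims derived the case of cofinal $k$-graphs \cite{CaHS}. Without a faithful trace one can treat one extension at a time \cite{Spi,BD,Mou}, and Gabe has settled the traceless case \cite{Gabe}. For non-cofinal $2$-graphs even stable finiteness is delicate, see \cite{aHNS}.

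Our main result removes all assumptions on traces and ideals. \emph{If a separable $C^*$-algebra is topologically graded by a countable amenable group and its unit fiber is AF, then it is quasidiagonal if and only if it is stably finite}, see Theorems~\ref{thm:crossed} and~\ref{thm:graded}. It applies to every action of an amenable group on an AF algebra or on a zero-dimensional space. It also applies to the gauge-invariant quotients of Nica-Toeplitz algebras with AF coefficients, see Theorem~\ref{thm:product systems}. For $\Z^2$ we show in addition that the only obstruction is a non-zero positive coboundary in $K_0$, see Theorem~\ref{thm:Z2}.

The difficulty is that projections in a stably finite algebra may be forced to have incomparable orders of magnitude in any matrix model. Following Spielberg \cite{Spi} and Brown \cite{NB}, we record their sizes by a total order on $K_0$. Each order of magnitude carries a trace on a subquotient. But there may be infinitely many such levels, even densely ordered, so one cannot pass through them by induction. We treat all levels at once. The idea of lifting through an ideal of tracially small elements is taken from Schafhauser's proof of the Tikuisis-White-Winter theorem \cite{Sch2}. Our ideal lies in the relative commutant of the coefficient algebra, and consists of the elements that are small relative to \emph{every} projection of that algebra. A F{\o}lner sequence gives a projection which is invariant modulo this ideal. We compute the equivariant $K$-theory of the ideal by the methods of Higson-Kasparov \cite{HK} and Meyer-Nest \cite{MN}. It turns out that the obstruction to lifting the projection is a family of indices, one for each level, and that stable finiteness lets us make all of them vanish.

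The rank one results quoted above also give embeddings into AF algebras. We do not prove this, and we do not treat spaces of positive dimension. The general question of Blackadar and Kirchberg is not settled here.

Section~\ref{sec:prelim} fixes terminology and states the results that we import. Section~\ref{sec:main} contains the lifting argument, for actions which are free on a central subalgebra. In section~\ref{sec:crossed} we pass to arbitrary actions and to graded algebras, and we work out the case of $\Z^2$. Product systems and higher-rank graphs are the subject of section~\ref{sec:product}.

\section{Preliminaries}\label{sec:prelim}

All groups and semigroups are countable and discrete, and AF algebras are separable. We write $C^+$ for the algebra obtained by adjoining a unit to $C$.

\subsection{Stable finiteness and quasidiagonality}
A $C^*$-algebra $C$ is \emph{stably finite} if every isometry in every $M_n(C^+)$ is unitary. Then no non-zero projection in $M_n(C)$ has class $0$ in $K_0(C)$. A separable $C$ is \emph{quasidiagonal} if there are completely positive contractions $\psi_j:C\to M_{k_j}$ with
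$$
\lim_j\|\psi_j(ab)-\psi_j(a)\psi_j(b)\|=0,\qquad \limsup_j\|\psi_j(a)\|=\|a\|,\qquad a,b\in C.
$$
The matrix algebras here may be replaced by AF algebras. Both properties pass to subalgebras and are unchanged by tensoring with the compact operators $\KK$. Quasidiagonality implies stable finiteness. See \cite[Chapter 7]{BO}.

The class of AF algebras is closed under ideals, quotients, sequential inductive limits, extensions \cite{LB}, and Morita equivalence of separable algebras. We use Elliott's classification and the Effros-Handelman-Shen theorem freely, see \cite{Dav}. We also use that every state on $K_0$ of a unital exact $C^*$-algebra is induced by a tracial state \cite{BR,Haa}.

\begin{rem}\label{rem:total order}
Let $H$ be an abelian group and let $H_+\subseteq H\setminus\{0\}$ be closed under addition. Then $H\otimes\Q$ has a translation invariant total order in which the elements of $H_+$ are strictly positive. Indeed, the positive rational combinations of elements of $H_+$ form a cone not containing $0$, and a maximal such cone containing it defines a total order.
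\end{rem}

\subsection{Product systems over right LCM semigroups}
We follow \cite[Section 1]{KL}. A left cancellative monoid $P$ is \emph{right LCM} if each intersection $pP\cap qP$ is empty or of the form $rP$. Its group of units is $P^*$. A \emph{controlled map} is a unital homomorphism $\theta:P\to\PP$ of right LCM semigroups such that $\theta(P^*)=\PP^*$ and, whenever $pP\cap qP=rP$, we have $\theta(p)\PP\cap\theta(q)\PP=\theta(r)\PP$, and $\theta(p)=\theta(q)$ only if $p=q$.

Let $X=\bigsqcup_{p\in P}X_p$ be a compactly aligned product system with coefficient algebra $A=X_e$. Its \emph{Nica-Toeplitz algebra} $\NT(X)$ is generated by a universal Nica covariant representation $i$. By \cite[Proposition 2.10]{KL},
\begin{equation}\label{eq:Wick}
i(X_p)^*i(X_q)\subseteq
\begin{cases}
\clsp\, i(X_{p^{-1}r})\,i(X_{q^{-1}r})^* & \text{if } pP\cap qP=rP,\\
\{0\} & \text{if } pP\cap qP=\emptyset.
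\end{cases}
\end{equation}
For $h\in P^*$ we have $\clsp\, i(X_h)i(X_h)^*=i(A)$, see \cite[Remark 1.3]{KL}.

\subsection{Graded algebras and crossed products}
Let $G$ be amenable. Then full and reduced crossed products agree, and the canonical expectation $E:B\rtimes G\to B$ is faithful. We write $u_g$ for the implementing unitaries. A $C^*$-algebra $C$ is \emph{topologically graded} by closed subspaces $C_g$, $g\in G$, if these span a dense subspace, $C_gC_h\subseteq C_{gh}$, $C_g^*=C_{g^{-1}}$, and there is a conditional expectation onto $C_e$ which vanishes on $C_g$ for $g\ne e$. Then $C$ is the cross-sectional algebra of the Fell bundle $\{C_g\}_{g\in G}$, see \cite[Chapters 19 and 20]{Exel}.

\begin{lem}\label{lem:smash}
If $C$ is separable and topologically graded by an amenable group $G$, and $C_e$ is AF, then $C\otimes\KK(\ell^2G)\cong B\rtimes G$ for an action of $G$ on an AF algebra $B$.
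\end{lem}
\begin{proof}
Put $B=\clsp\{C_{g^{-1}h}\otimes e_{g,h}:g,h\in G\}$ and let $G$ act by left translation of the indices. The isomorphism is Katayama duality \cite{Kat}, cf. \cite[Chapters 26 and 27]{Exel}. The ideal of $B$ generated by the hereditary subalgebra $C_e\otimes e_{g,g}$ is Morita equivalent to $C_e$, hence AF. Finite sums of these ideals are AF by the extension theorem, and their union is dense in $B$.
\end{proof}

Every group $G$ has a free minimal action on a compact metrizable zero-dimensional space $Y$: take a suitable metrizable factor of a minimal subset of $\beta G$. Given a free action on a compact metrizable zero-dimensional space $Y$, a \emph{$G$-algebra over $Y$} is a unital $G$-$C^*$-algebra whose center contains $C(Y)$ unitally and equivariantly.

\begin{lem}\label{lem:free}
Let $G$ be amenable, let $(B,\alpha)$ be an AF $G$-algebra over $Y$, and put $C=B\rtimes G$.
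\begin{itemize}
\item[(i)] Every non-zero ideal of $C$ has non-zero intersection with $B$.
\item[(ii)] If $I\subseteq B$ is an invariant ideal, then two positive homomorphisms $K_0(I\rtimes G)\to\R$ which agree on $K_0(I)$ are equal.
\end{itemize}
\end{lem}
\begin{proof}
For finite $S\subseteq G\setminus\{e\}$ there are projections $z_j\in C(Y)$ with sum $1$ and $z_j\alpha_s(z_j)=0$ for $s\in S$. Then $\sum_jz_jcz_j=E(c)$ for $c$ supported in $S\cup\{e\}$. So $E$ is a point-norm limit of such sums. It therefore maps every ideal into itself, which gives (i).

The group $K_0(I\rtimes G)$ is the inductive limit of the groups $K_0(pCp)$, where $p$ runs through an approximate unit of projections in $I$. A positive homomorphism $K_0(pCp)\to\R$ is induced by a bounded trace $\tau$ on $pCp$. The projections $z_jp$ have sum $p$, so $\tau=\tau\circ E$. Since $pBp$ is AF, $\tau|_{pBp}$ is determined by its values on $K_0(pBp)$. This gives (ii).
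\end{proof}

\subsection{Equivariant Kasparov theory}
We use Kasparov's groups $KK^G_*$ and the descent homomorphism \cite{Kas}. We regard $KK^G$ as a triangulated category of separable $G$-$C^*$-algebras with countable direct sums \cite{MN}. Three facts are needed.

\begin{itemize}
\item[(K1)] Forgetting the action and restricting to $\C\delta_e\subseteq c_0(G)$ gives an isomorphism $KK^G_*(c_0(G),J)\cong K_*(J)$, see \cite[Section 3.2]{MN}.
\item[(K2)] If $G$ is amenable, then $\C$ lies in the localizing subcategory generated by the algebras $c_0(G/H)$ with $H$ finite. This is the Higson-Kasparov theorem \cite{HK} in the form of \cite[Sections 8 and 9]{MN}.
\item[(K3)] Let $(J,\sigma)$ be a separable $G$-algebra and $h$ a projection in its multiplier algebra with $\sigma_g(h)-h\in J$ for all $g$. Suppose that the odd cycle $(J,2h-1)$ has class $0$ in $KK_1^G(\C,J)$. Then there are countably generated equivariant Hilbert $J$-modules $\EE_\pm$ with the following property. On $\EE=J\oplus\EE_+\oplus\EE_-$ the operator $h\oplus1\oplus0$ is joined to an invariant projection by a norm continuous path of operators which are invariant projections modulo $\KK(\EE)$. This says that homotopy of cycles agrees with operator homotopy up to degenerate cycles, see \cite[Theorem 19]{Ska} and \cite[Remarque 5.11(2)]{BS}.
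\end{itemize}

\begin{lem}\label{lem:localizing}
If an amenable group $G$ acts freely on a compact metrizable zero-dimensional space $Y$, then $C(Y)$ lies in the localizing subcategory of $KK^G$ generated by $c_0(G)$.
\end{lem}
\begin{proof}
By (K2), $C(Y)$ lies in the localizing subcategory generated by the algebras $c_0(G/H)\otimes C(Y)$ with $H$ finite. The action of $H$ has a clopen fundamental domain $Y_H$. So $c_0(G/H)\otimes C(Y)\cong c_0(G)\otimes C(Y_H)$, with the trivial action on $C(Y_H)$. Finally, $C(Y_H)$ lies in the localizing subcategory of $KK$ generated by $\C$.
\end{proof}

\section{Almost invariant projections in a relative commutant}\label{sec:main}

The aim of this section is Theorem~\ref{thm:free case}, which produces quasidiagonal approximations from an invariant way of measuring projections in a totally ordered group.

\subsection{Levels}
\begin{assump}\label{assump}
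The group $G$ is amenable, $(B,\alpha)$ is an AF $G$-algebra over $Y$, and $C=B\rtimes G$. Further, $\Gamma$ is a countable totally ordered rational vector space, and $\kappa:K_0(B)\to\Gamma$ is a $G$-invariant homomorphism with $\kappa(p):=\kappa([p])>0$ for every non-zero projection $p\in B$. Passing to a convex subgroup, we assume that $\kappa(1)$ is an order unit of $\Gamma$.
\end{assump}

For non-zero projections $p,p'\in B$ write $p\preceq p'$ if $\kappa(p)\le n\kappa(p')$ for some $n\in\N$. The equivalence classes of this preorder are called \emph{levels}. They form a countable totally ordered set $\Sigma$. For each $\lambda\in\Sigma$ fix a projection $p_\lambda$ of level $\lambda$. Let $B_\lambda$ be the ideal of $B$ generated by all projections of level at most $\lambda$. It is invariant, and all its non-zero projections have level at most $\lambda$. Put $C_\lambda=B_\lambda\rtimes G$. On the convex subgroup of $\Gamma$ generated by $\kappa(p_\lambda)$, the formula
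$$
\langle\gamma\rangle_\lambda=\sup\{t\in\Q:t\kappa(p_\lambda)\le\gamma\}
$$
defines a positive homomorphism to $\R$.

\begin{defn}
We call $\kappa$ \emph{unobstructed} if for each $\lambda\in\Sigma$, every positive homomorphism $K_0(C_\lambda)\to\R$ which equals $\langle\kappa(\cdot)\rangle_\lambda$ on $K_0(B_\lambda)$ vanishes on the kernel of $K_0(C_\lambda)\to K_0(C)$.
\end{defn}

The kernel in question is the range of an index map. So this is a version, at every level, of the index condition used for a single extension in \cite{Spi,BD}.

\begin{lem}\label{lem:exists kappa}
Let $G$ be amenable and let $B$ be an AF $G$-algebra over $Y$. If $C=B\rtimes G$ is stably finite, then there is an unobstructed $\kappa$.
\end{lem}
\begin{proof}
By Remark~\ref{rem:total order}, $\Gamma=K_0(C)\otimes\Q$ has a total order in which the classes of non-zero projections are strictly positive. Let $\kappa:K_0(B)\to\Gamma$ be the natural map. It is invariant because each $\alpha_g$ is inner in $C$. Each class in $K_0(C_\lambda)$ is bounded above and below by multiples of a projection in $B_\lambda$. So $\langle\cdot\rangle_\lambda$ is defined on the range of $K_0(C_\lambda)\to\Gamma$. The composition is a positive homomorphism which extends $\langle\kappa(\cdot)\rangle_\lambda$ and vanishes on the kernel of $K_0(C_\lambda)\to K_0(C)$. By Lemma~\ref{lem:free}(ii) there is no other positive extension.
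\end{proof}

\subsection{The ideal of small elements}
A totally ordered group is a dimension group. So there are a unital AF algebra $M$ with $K_0(M)=\Gamma$ and a unital homomorphism $\varphi:B\to M$ inducing $\kappa$. Put
$$
L=M\otimes\KK(\ell^2(G\times\N)).
$$
Let $\pi$ be the regular representation of $C$ by multipliers of $L$. Thus $\pi(b)$ is diagonal, with entry $\varphi(\alpha_g^{-1}(b))$ at $(g,i)$, and $\pi(u_s)$ translates $(g,i)$ to $(sg,i)$.

Fix a free ultrafilter $\omega$ on $\N$. The norm ultrapower $L_\omega$ has real rank zero and cancellation, and its ordered $K_0$-group is the ultrapower $V=\Gamma^\omega$. This is a totally ordered vector space over the ultrapower $\Q^\omega$. We let $\pi(C)$ act on $L_\omega$ coordinatewise and put
$$
D=L_\omega\cap\pi(B)',\qquad \sigma_g=\Ad\pi(u_g)|_D.
$$
Then $\sigma$ is an action of $G$ on $D$. Each projection $q\in D$ defines a positive homomorphism
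$$
f_q:K_0(B)\to V,\qquad f_q(p)=[\pi(p)q].
$$
Inequalities between such homomorphisms refer to their values on projections.

Fix a left F{\o}lner sequence $(F_n)$, and let $N\in\Q^\omega$ be the class of $(|F_n|)_n$. The diagonal projections $1_{F_n\times\{1\}}\in L$ define a projection
$$
h\in D\qquad\text{with}\qquad f_h=N\kappa.
$$
We want to perturb $h$ to an almost invariant projection. The allowed perturbations are as follows.

\begin{defn}
A homomorphism $f:K_0(B)\to V$ is \emph{small} if $|f(p)|\le\varepsilon N\kappa(p)$ for every projection $p\in B$ and every rational $\varepsilon>0$. A projection $q\in D$ is \emph{small} if $f_q$ is. We denote by $J$ the closed ideal of $D$ generated by the small projections.
\end{defn}

Since $\kappa$ is invariant, so is $J$. By the F{\o}lner condition, $\sigma_g(h)-h$ is a difference of two small projections. Hence
\begin{equation}\label{eq:h invariant}
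\sigma_g(h)-h\in J,\qquad g\in G.
\end{equation}
As $K_0(B)$ is countable, a diagonal argument shows that for each small $f$ there is $\delta=(\delta_n)_n\in\Q^\omega$ with $\delta_n>0$, $\lim_\omega\delta_n=0$ and
\begin{equation}\label{eq:delta}
-\delta N\kappa\le f\le\delta N\kappa.
\end{equation}

\begin{lem}\label{lem:structure}
Let $q,r\in D$ be projections.
\begin{itemize}
\item[(i)] If $f_q\le f_r$, then $q\precsim r$ in $D$. If $f_q=f_r$, then $q\sim r$. Every positive small homomorphism has the form $f_q$.
\item[(ii)] There is a projection $r'\le r$ in $D$ with $r'q=0$ and $f_{r'}\ge f_r-f_q$.
\item[(iii)] Every separable subset of $J$ lies in $q'Dq'$ for some small projection $q'$.
\item[(iv)] $K_1(J)=0$, and $[q]\mapsto f_q$ is an isomorphism of $K_0(J)$ onto the group of small homomorphisms.
\end{itemize}
\end{lem}
\begin{proof}
Write $B$ as the closure of an increasing union of unital finite-dimensional subalgebras $B^{(k)}$, and put $L^{(k)}=L\cap\pi(B^{(k)})'$. Choose one minimal projection $p_j$ in each simple summand of $B^{(k)}$. Invariance of $\kappa$ gives
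$$
L^{(k)}\cong\bigoplus_j\pi(p_j)L\pi(p_j)\cong\bigoplus_j\varphi(p_j)M\varphi(p_j)\otimes\KK.
$$
Thus $L^{(k)}$ is AF. Equivalence and subequivalence of its projections $q$ are detected by the homomorphisms $K_0(B^{(k)})\to\Gamma$, $[p]\mapsto[\pi(p)q]$. Every positive homomorphism bounded by a multiple of $\kappa$ arises in this way.

Averaging over the unitary groups of the $B^{(k)}$ and a diagonal argument show the following. Every countable subset of $D$ lies in an ultraproduct $\prod_\omega D_n$, where $D_n$ is a finite-dimensional subalgebra of $L^{(k(n))}$ and $\lim_\omega k(n)=\infty$. Conversely, every such ultraproduct lies in $D$. We may always replace $k(n)$ by a sequence tending to infinity more slowly. Projections and unitaries are represented by sequences of the same kind.

(i). For each $k$, the assumed relation between $f_q$ and $f_r$ holds on $K_0(B^{(k)})$ at $\omega$-almost every coordinate. If $k(n)$ grows slowly enough, it holds on $K_0(B^{(k(n))})$ at coordinate $n$, and we compare $q_n$ with $r_n$ in $L^{(k(n))}$. In the same way a positive small $f$ is represented by positive homomorphisms $K_0(B^{(k(n))})\to\Gamma$ bounded by $|F_n|\kappa$. These are realized by projections $q_n\in L^{(k(n))}$.

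(ii). Take $r'_n=r_n\wedge(1-q_n)$ in $D_n$. Then $r_n-r_n'\precsim q_n$.

(iii). It suffices to treat a sequence of elements $x_jq_jy_j$, where $x_j,y_j\in D$ and the $q_j$ are small projections. In $D_n$, the left and right supports of $x_{j,n}q_{j,n}y_{j,n}$ are subequivalent to $q_{j,n}$. Let $q_n'$ be the supremum of these supports over $j\le l(n)$. Its class is at most $2\sum_{j\le l(n)}[q_{j,n}]$. Finite sums of small homomorphisms are small, so $q'=(q'_n)_n$ is small if $l(n)$ tends to infinity slowly enough.

(iv). Isometries on the factor $\ell^2(\N)$ commute with $\pi(C)$. They let us move projections and unitaries from matrix algebras over $J$ into $J$. By (iii), $K_*(J)$ is the inductive limit of the $K$-groups of the corners $qDq$ with $q$ small. A unitary in such a corner is represented by unitaries in finite-dimensional algebras. It is therefore an exponential, and $K_1(J)=0$. By (i) and (iii), the semigroup of classes of projections in $J$ is the semigroup of positive small homomorphisms. By \eqref{eq:delta}, every small $f$ is a difference $(f+\delta N\kappa)-\delta N\kappa$ of positive small ones.
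\end{proof}

\subsection{The equivariant $K$-theory of $J$}
For $\lambda\in\Sigma$ put
$$
V_\lambda=\{v\in V:|v|\le\varepsilon N\kappa(p_\lambda)\text{ for all rational }\varepsilon>0\}.
$$
This is a convex subgroup. Let $I_\lambda$ be the ideal of $L_\omega$ generated by the projections with class in $V_\lambda$. Then $K_0(L_\omega/I_\lambda)=V/V_\lambda$ as ordered groups. We adjoin a least element $0$ to $\Sigma$, write $\Sigma_0=\Sigma\cup\{0\}$, and let $B_0$, $V_0$ and $I_0$ be zero. The definition of smallness gives
\begin{equation}\label{eq:J times B}
J\,\pi(B_\lambda)\subseteq I_\lambda,\qquad\lambda\in\Sigma_0.
\end{equation}
Hence there are homomorphisms
$$
\rho_\lambda:(J\otimes B/B_\lambda)\rtimes G\to L_\omega/I_\lambda,\qquad (x\otimes b)u_g\longmapsto x\pi(bu_g).
$$

A \emph{$\Sigma_0$-module} is a family of abelian groups $(H_\lambda)_{\lambda\in\Sigma_0}$ with compatible homomorphisms $H_\lambda\to H_\mu$ for $\lambda\le\mu$. An example is $\VV=(V/V_\lambda)_\lambda$ with the quotient maps. The next lemma replaces an induction over the levels.

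\begin{lem}\label{lem:injective}
The functor $\Hom(\,\cdot\,,\VV)$ is exact on $\Sigma_0$-modules.
\end{lem}
\begin{proof}
We must extend a morphism $f:H'\to\VV$ from a submodule $H'\subseteq H$ to $H$. After tensoring with $\Q$ we may assume that all groups are rational vector spaces. By Zorn's lemma it suffices to extend $f$ to the submodule generated by $H'$ and one element $x\in H_\lambda$.

Let $x_\mu\in H_\mu$ be the image of $x$, for $\mu\ge\lambda$. For those $\mu$ with $x_\mu\in H'_\mu$, the cosets $f(x_\mu)\subseteq V$ form a countable chain under inclusion. Each of them is a countable intersection of closed intervals of $V$. In an ultrapower, a countable family of closed intervals with the finite intersection property has non-empty intersection. So the cosets have a common element $v$; if there are none we take $v=0$. The assignment $x_\mu\mapsto v+V_\mu$, $\mu\ge\lambda$, defines the required extension.
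\end{proof}

Let $J_0$ run through the separable invariant $C^*$-subalgebras of $J$. For a separable $G$-algebra $U$ and $i\in\Z/2$, define
$$
\Psi_i(U)=\varinjlim_{J_0}KK_i^G(U,J_0),\qquad
\Phi_i(U)=\Hom\Big(\big(K_i((U\otimes B/B_\lambda)\rtimes G)\big)_{\lambda\in\Sigma_0},\VV\Big).
$$
Given $z\in KK_i^G(U,J_0)$, tensor with $B/B_\lambda$, apply descent and compose with $\rho_\lambda$. We obtain maps
$$
K_i((U\otimes B/B_\lambda)\rtimes G)\longrightarrow K_0((J_0\otimes B/B_\lambda)\rtimes G)\longrightarrow V/V_\lambda,
$$
which are compatible as $\lambda$ varies. This defines a natural transformation $\Theta:\Psi_*\to\Phi_*$ of contravariant functors on $KK^G$.

\begin{prop}\label{prop:duality}
The map $\Theta:\Psi_*(C(Y))\to\Phi_*(C(Y))$ is bijective.
\end{prop}
\begin{proof}
Both functors are cohomological and turn countable direct sums into products. For $\Psi_*$ this holds because any countably many of the $J_0$ lie in a single one. For $\Phi_*$ it follows from Lemma~\ref{lem:injective}, since $U\mapsto K_*((U\otimes B/B_\lambda)\rtimes G)$ is homological and preserves direct sums. So the algebras $U$ for which $\Theta$ is bijective in both degrees form a localizing subcategory. By Lemma~\ref{lem:localizing} it suffices to consider $U=c_0(G)$.

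By (K1), $\Psi_*(c_0(G))=K_*(J)$. The map $b\mapsto\delta_e\otimes b$ identifies $K_*(B/B_\lambda)$ with $K_*((c_0(G)\otimes B/B_\lambda)\rtimes G)$. Since $B$ is AF, $\Phi_1(c_0(G))=0$ and $K_0(B/B_\lambda)=K_0(B)/K_0(B_\lambda)$. Thus an element of $\Phi_0(c_0(G))$ is determined by its component at $0\in\Sigma_0$. This component is an arbitrary homomorphism $f:K_0(B)\to V$ with $f(K_0(B_\lambda))\subseteq V_\lambda$ for all $\lambda$, that is, an arbitrary small homomorphism. Under these identifications $\Theta$ sends $[q]$ to $f_q$. Lemma~\ref{lem:structure}(iv) finishes the proof.
\end{proof}

\subsection{The obstruction class}
The elements of $\pi(C(Y))$ are central multipliers of $D$. Call $J_0$ \emph{admissible} if it contains the elements \eqref{eq:h invariant} and is closed under multiplication by $h$ and by $\pi(C(Y))$. Admissible subalgebras are cofinal. For each of them, the action of $C(Y)$ on $J_0$ and the operator $2h-1$ form an odd equivariant Kasparov cycle. The classes of these cycles are compatible with inclusions, so they define an element
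$$
o\in\Psi_1(C(Y)).
$$

\begin{prop}\label{prop:vanishing}
If $\kappa$ is unobstructed, then $o=0$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:duality} it suffices to show that $\Theta(o)(x)=0$ for all $\lambda\in\Sigma_0$ and $x\in K_1((C(Y)\otimes B/B_\lambda)\rtimes G)$.

Fix an admissible $J_0$ and put $\widetilde J_0=J_0+h\pi(C(Y))\subseteq D$. For a non-zero projection $p\in C(Y)$, the projection $h\pi(p)$ is not small. So we have an equivariant extension $0\to J_0\to\widetilde J_0\to C(Y)\to0$. Consider the algebra
$$
R=\big((\widetilde J_0\otimes B)/(J_0\otimes B_\lambda)\big)\rtimes G
$$
and its orthogonal ideals
$$
R_1=(J_0\otimes B/B_\lambda)\rtimes G,\qquad R_2=(C(Y)\otimes B_\lambda)\rtimes G.
$$
We have $R/(R_1\oplus R_2)=(C(Y)\otimes B/B_\lambda)\rtimes G$. The index of $x$ is a pair $(x_1,x_2)\in K_0(R_1)\oplus K_0(R_2)$, and its image in $K_0(R)$ is zero.

The component $x_1$ is the index of $x$ for the extension with middle term $R/R_2=(\widetilde J_0\otimes B/B_\lambda)\rtimes G$. The Busby map of this extension is compression by $h$. So the extension represents the descent of our cycle tensored with $B/B_\lambda$, and
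$$
\Theta(o)(x)=\pm(\rho_\lambda)_*(x_1).
$$
By \eqref{eq:J times B}, the formula for $\rho_\lambda$ defines a homomorphism $\widetilde\rho:R\to L_\omega/I_\lambda$. Therefore
\begin{equation}\label{eq:index sum}
(\rho_\lambda)_*(x_1)+(\widetilde\rho|_{R_2})_*(x_2)=0\qquad\text{in }V/V_\lambda.
\end{equation}
If $\lambda=0$, then $R_2=0$ and we are done.

Let $\lambda\in\Sigma$. The component $x_2$ is the index of $x$ for the extension with middle term $R/R_1=(C(Y)\otimes B)\rtimes G$, so it vanishes in $K_0$ of that algebra. Multiplication $C(Y)\otimes B\to B$ is an equivariant homomorphism. It carries $x_2$ to an element $y$ in the kernel of $K_0(C_\lambda)\to K_0(C)$. Let $\eta$ be the restriction of $\widetilde\rho$ to $(1\otimes B_\lambda)\rtimes G=C_\lambda$, so that
$$
\eta(bu_g)=h\pi(bu_g)+I_\lambda.
$$
Then $\widetilde\rho|_{R_2}$ is multiplication followed by $\eta$, and the second term in \eqref{eq:index sum} is $\eta_*(y)$.

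The homomorphism $\eta_*:K_0(C_\lambda)\to V/V_\lambda$ is positive, and $\eta_*([p])=N\kappa(p)+V_\lambda$ for projections $p\in B_\lambda$. Hence it takes values in the convex subgroup generated by $N\kappa(p_\lambda)+V_\lambda$. By the definition of $V_\lambda$, this subgroup embeds in $\R$ through the positive homomorphism
$$
v+V_\lambda\longmapsto\sup\{t\in\Q:tN\kappa(p_\lambda)\le v\}.
$$
The composition with $\eta_*$ equals $\langle\kappa(\cdot)\rangle_\lambda$ on $K_0(B_\lambda)$. As $\kappa$ is unobstructed, it vanishes on $y$. So $\eta_*(y)=0$, and $\Theta(o)(x)=0$ by \eqref{eq:index sum}.
\end{proof}

\subsection{Lifting}
The vanishing of $o$ lets us correct $h$ after adding auxiliary modules. The next lemma shows that there is room for these modules inside $h$ and inside its complement.

\begin{lem}\label{lem:room}
Let $J_0\subseteq J$ be separable and invariant. There are partial isometries $s^\pm_{g,i}\in D$, $(g,i)\in G\times\N$, with mutually orthogonal ranges, whose source projections act as units on $J_0$, and such that
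$$
\sigma_t(s^\pm_{g,i})=s^\pm_{tg,i},\qquad J_0s^\pm_{g,i}=0,\qquad hs^+_{g,i}=s^+_{g,i},\qquad hs^-_{g,i}=0.
$$
\end{lem}
\begin{proof}
By Lemma~\ref{lem:structure}(iii) there is a small projection $q$ with $J_0\subseteq qDq$. Choose $\delta$ as in \eqref{eq:delta} for $f_q$. Choose non-empty finite sets $W_n\subseteq G$ which exhaust $G$ along $\omega$, so slowly that $\lim_\omega|W_n|^2\delta_n=0$ and, for $\omega$-almost all $n$, at least half of the elements $x\in F_n$ satisfy $W_nx\subseteq F_n$. Among these elements take a maximal subset $T_n$ for which the sets $W_nx$, $x\in T_n$, are disjoint. Then $|T_n|\ge|F_n|/(2|W_n|^2)$.

Let $r^+,r^-\in D$ be represented by the diagonal projections $1_{T_n\times\{1\}}$ and $1_{T_n\times\{2\}}$. The projections $\sigma_g(r^\pm)$, $g\in G$, are mutually orthogonal, with $\sigma_g(r^+)\le h$ and $\sigma_g(r^-)h=0$. Moreover $f_{r^\pm}\ge mf_q$ for every $m\in\N$. By Lemma~\ref{lem:structure}(ii) we may shrink $r^\pm$ so that also $qr^\pm=0$, keeping these properties. Repeated use of Lemma~\ref{lem:structure}(i) gives partial isometries $s_i^\pm$, $i\in\N$, with source $q$ and mutually orthogonal ranges under $r^\pm$. Put $s^\pm_{g,i}=\sigma_g(s_i^\pm)$. Since $J_0$ is invariant, $\sigma_g(q)$ acts as a unit on it, and $J_0s^\pm_{g,i}=\sigma_g(J_0s_i^\pm)=0$.
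\end{proof}

\begin{prop}\label{prop:lifting}
Suppose that $o=0$. For every finite $S\subseteq G$ and $\varepsilon>0$ there is a projection $h'\in D$ with $h'-h\in J$ and $\|\sigma_s(h')-h'\|<\varepsilon$ for $s\in S$.
\end{prop}
\begin{proof}
Restricting along $\C\to C(Y)$, we find an admissible $J_0$ for which $(J_0,2h-1)$ has class $0$ in $KK_1^G(\C,J_0)$. Let $\EE=J_0\oplus\EE_+\oplus\EE_-$ be as in (K3) and put $H=h\oplus1\oplus0$. We write $\sigma$ also for the induced actions on operators between equivariant modules.

In the fixed point algebra of $\LL(\EE)/\KK(\EE)$, the image of $H$ is homotopic through projections to the image of an invariant projection $H_1\in\LL(\EE)$. So the two images are conjugate by a product $\exp(ia_1)\cdots\exp(ia_m)$, where the $a_j$ are self-adjoint and invariant. Lift the $a_j$ to self-adjoint elements of $\LL(\EE)$ and average the lifts over a F{\o}lner set. The averages are still lifts, and they are as nearly $S$-invariant as we wish. Conjugating $H_1$ by the product of their exponentials, we obtain $k\in\KK(\EE)$ such that $H+k$ is a projection with
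\begin{equation}\label{eq:H+k}
\|\sigma_s(H+k)-(H+k)\|<\varepsilon,\qquad s\in S.
\end{equation}

Next we replace $\EE_\pm$ by the module $\HH=J_0\otimes\ell^2(G\times\N)$, on which $G$ acts by $\sigma$ tensored with left translation. Kasparov's stabilization theorem gives adjointable isometries $v_\pm:\EE_\pm\to J_0\otimes\ell^2(\N)$. For a finite set $F\subseteq G$ define isometries $w_\pm:\EE_\pm\to\HH$ by
$$
(w_\pm\xi)(g)=|F|^{-1/2}\,1_F(g)\,\sigma_g(v_\pm)\xi,\qquad g\in G.
$$
The operator $\sigma_s(w_\pm)$ is given by the same formula with $sF$ in place of $F$. Hence $\|\sigma_s(w_\pm)-w_\pm\|^2\le|sF\triangle F|/|F|$. The isometry $w=1\oplus w_+\oplus w_-$ intertwines the operators $h\oplus1\oplus0$ on $\EE$ and on $J_0\oplus\HH\oplus\HH$. So $(h\oplus1\oplus0)+wkw^*$ is a projection on the latter module. It satisfies \eqref{eq:H+k} if $F$ is sufficiently invariant. We may thus assume that $\EE_\pm=\HH$.

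Now $\KK(\EE)=J_0\otimes\KK(\ell^2(\Omega))$, where $\Omega$ is the disjoint union of a point $0$ and two copies of $G\times\N$. Put $s_0=1$. For the other $a\in\Omega$ let $s_a$ be the corresponding partial isometry from Lemma~\ref{lem:room}. Then $xs_a^*s_by=\delta_{a,b}\,xy$ for $x,y\in J_0$. Therefore
$$
\iota(x\otimes e_{a,b})=s_axs_b^*
$$
defines an equivariant homomorphism $\iota:\KK(\EE)\to J$. It satisfies $h\iota(k')=\iota(Hk')$ for all $k'\in\KK(\EE)$. Put $h'=h+\iota(k)$. This element is self-adjoint, and
$$
(h')^2=h+\iota(Hk+kH+k^2)=h+\iota(k)=h'.
$$
Since $\sigma_s(H)-H=(\sigma_s(h)-h)\otimes e_{0,0}$, we have $\sigma_s(h')-h'=\iota\big(\sigma_s(H+k)-(H+k)\big)$. The conclusion follows from \eqref{eq:H+k}.
\end{proof}

\begin{thm}[Quasidiagonality over a free action]\label{thm:free case}
Under the assumptions \ref{assump}, if $\kappa$ is unobstructed then $B\rtimes G$ is quasidiagonal.
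\end{thm}
\begin{proof}
Propositions~\ref{prop:vanishing} and~\ref{prop:lifting} give projections $h_j\in D$ with $h_j-h\in J$ and $\|\sigma_g(h_j)-h_j\|\to0$ for all $g\in G$. They commute with $\pi(B)$ and asymptotically commute with each $\pi(u_g)$. So $c\mapsto(h_j\pi(c)h_j)_j$ induces a homomorphism
$$
C\longrightarrow\prod_jL_\omega\Big/\bigoplus_jL_\omega.
$$
Let $p\in B$ be a non-zero projection, of level $\lambda$. Then $h\pi(p)\notin I_\lambda$, while $(h_j-h)\pi(p)\in I_\lambda$ by \eqref{eq:J times B}. So each $h_j\pi(p)$ is a non-zero projection. The homomorphism is therefore injective on the AF algebra $B$. By Lemma~\ref{lem:free}(i) it is injective on $C$.

Represent $h_j$ by projections $h_{j,n}\in L$. For a suitable choice of indices $n(j)$, the completely positive contractions $c\mapsto h_{j,n(j)}\pi(c)h_{j,n(j)}$ into the AF algebra $L$ are asymptotically multiplicative and recover the norm of $C$.
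\end{proof}

\section{Crossed products and graded algebras}\label{sec:crossed}

\subsection{Arbitrary amenable groups}
It remains to remove the unit and the central subalgebra. The device of tensoring with an auxiliary action is familiar from \cite{ORS}.

\begin{thm}[Quasidiagonality of crossed products]\label{thm:crossed}
Let a countable amenable group $G$ act on an AF algebra $B$. Then $B\rtimes G$ is quasidiagonal if and only if it is stably finite.
\end{thm}
\begin{proof}
Assume that $B\rtimes G$ is stably finite. We first check that $B^+\rtimes G$ is stably finite. It is a split extension of $C^*(G)$ by $B\rtimes G$, and $C^*(G)$ has a faithful trace. So an isometry $v\in M_n(B^+\rtimes G)$ has a unitary image $w\in M_n(C^*(G))$. Then $vw^*$ is an isometry in $1+M_n(B\rtimes G)$, hence unitary, and so is $v$. We may thus assume that $B$ is unital.

Let $G$ act freely and minimally on a compact metrizable zero-dimensional space $Y$. An invariant probability measure has full support. So $C(Y)\rtimes G$ has a faithful trace and is stably finite. By Lemma~\ref{lem:exists kappa} and Theorem~\ref{thm:free case} it is quasidiagonal, and hence embeds in some $\prod_jM_{k_j}/\bigoplus_jM_{k_j}$. Put $C=B\rtimes G$. Using the diagonal subgroup of $G\times G$ and exactness of $C$, we obtain embeddings
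$$
C\subseteq(B\otimes C(Y))\rtimes G\subseteq C\otimes(C(Y)\rtimes G)\subseteq\prod_jM_{k_j}(C)\Big/\bigoplus_jM_{k_j}(C).
$$
The last algebra is stably finite, so $(B\otimes C(Y))\rtimes G$ is stably finite. Now $B\otimes C(Y)$ is an AF $G$-algebra over $Y$. By Lemma~\ref{lem:exists kappa} and Theorem~\ref{thm:free case} its crossed product is quasidiagonal, and so is the subalgebra $C$.
\end{proof}

\begin{thm}[Quasidiagonality of graded algebras]\label{thm:graded}
Let $C$ be a separable $C^*$-algebra which is topologically graded by a countable amenable group, and suppose that $C_e$ is AF. Then $C$ is quasidiagonal if and only if it is stably finite.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:crossed} to the action in Lemma~\ref{lem:smash}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:graded} covers twisted and partial actions of amenable groups on AF algebras. It also covers every separable $C^*$-algebra with an action of a compact metrizable abelian group whose fixed point algebra is AF. For $B=\C$, Theorem~\ref{thm:crossed} recovers the quasidiagonality of $C^*(G)$ from \cite{TWW}, which we have not used. Amenability cannot be dropped: $C^*_r(G)$ is always stably finite, and by Rosenberg's theorem it is quasidiagonal only if $G$ is amenable, see \cite[Chapter 7]{BO}.
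\end{rem}

\subsection{Two commuting automorphisms}
For $\Z^2$, stable finiteness can be read off from the coefficient algebra. The criterion has the same form as Brown's for $\Z$ \cite{NB}, and as that of Rainone and Schafhauser for the MF property of reduced crossed products by free groups \cite{RS}.

\begin{thm}\label{thm:Z2}
Let $\alpha_1,\alpha_2$ be commuting automorphisms of an AF algebra $B$. The following are equivalent:
\begin{itemize}
\item[(i)] $B\rtimes\Z^2$ is quasidiagonal;
\item[(ii)] $B\rtimes\Z^2$ is stably finite;
\item[(iii)] the subgroup $H_B=\im(1-\alpha_{1*})+\im(1-\alpha_{2*})$ of $K_0(B)$ contains no non-zero positive element.
\end{itemize}
\end{thm}
\begin{proof}
The implication (i)$\Rightarrow$(ii) is general. Since $H_B$ vanishes in $K_0(B\rtimes\Z^2)$, (ii) implies (iii).

Assume (iii). The condition passes to $B^+$, so we may take $B$ unital. By Remark~\ref{rem:total order} there is a total order on $\Gamma=(K_0(B)/H_B)\otimes\Q$ for which the natural map $\kappa_0:K_0(B)\to\Gamma$ is strictly positive on non-zero projections. Let $Y$ be the square of the group of $2$-adic integers, on which $\Z^2$ acts freely by translation. Its Haar measure $\nu$ is rational on clopen sets. Put $B'=B\otimes C(Y)$, so that $K_0(B')=C(Y,K_0(B))$, and define $\kappa(f)=\int\kappa_0(f(y))\,d\nu(y)$. The assumptions \ref{assump} hold for $B'$ and $\kappa$. We claim that $\kappa$ is unobstructed.

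For any AF algebra $I$ with a $\Z^2$-action, two applications of the Pimsner-Voiculescu sequence give a natural exact sequence
$$
0\longrightarrow K_0(I)/H_I\longrightarrow K_0(I\rtimes\Z^2)\longrightarrow K_0(I)^{\Z^2}\longrightarrow0.
$$
Suppose that $y\in K_0(B'_\lambda\rtimes\Z^2)$ vanishes in $K_0(B'\rtimes\Z^2)$. The map $K_0(B'_\lambda)\to K_0(B')$ is injective. So $y$ has zero image in $K_0(B'_\lambda)^{\Z^2}$, and it comes from some $y_0\in K_0(B'_\lambda)$. The sequence for $B'$ shows that $y_0\in H_{B'}$, whence $\kappa(y_0)=0$. Any extension of $\langle\kappa(\cdot)\rangle_\lambda$ therefore vanishes on $y$. This proves the claim. By Theorem~\ref{thm:free case}, $B'\rtimes\Z^2$ is quasidiagonal, and it contains $B\rtimes\Z^2$.
\end{proof}

\begin{cor}\label{cor:Cantor}
Let $T_1,T_2$ be commuting homeomorphisms of a compact metrizable zero-dimensional space $Z$. Then $C(Z)\rtimes\Z^2$ is quasidiagonal if and only if every non-negative function of the form
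$$
(f_1-f_1\circ T_1)+(f_2-f_2\circ T_2),\qquad f_1,f_2\in C(Z,\Z),
$$
is identically zero.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:Z2} with $K_0(C(Z))=C(Z,\Z)$.
\end{proof}

\section{$C^*$-algebras associated to product systems}\label{sec:product}

\subsection{Gauge-invariant quotients of Nica-Toeplitz algebras}
Let $\theta:P\to\PP$ be a controlled map, where $\PP$ is a right LCM subsemigroup of an amenable group $G$. The basic case is $P=\PP$ and $\theta=\id$. The length function on a free monoid is another example. Let $X$ be a compactly aligned product system over $P$ with separable fibers.

By universality, $i(x)\mapsto i(x)\otimes u_{\theta(p)}$, $x\in X_p$, defines a homomorphism $\NT(X)\to\NT(X)\otimes C^*(G)$. Composing it with the canonical trace on the second factor, we see that $\NT(X)$ is topologically graded by
$$
\NT(X)_g=\clsp\{i(X_p)i(X_q)^*:\theta(p)\theta(q)^{-1}=g\},\qquad g\in G.
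$$
We call $\NT(X)_e$ the \emph{core}. An ideal is \emph{gauge-invariant} if it is generated by its intersection with the core.

\begin{lem}\label{lem:core}
If the coefficient algebra $A$ is AF, then so is the core.
\end{lem}
\begin{proof}
For $t\in\PP$ put $K_t=\clsp\{i(X_p)i(X_q)^*:\theta(p)=\theta(q)=t\}$. Distinct elements of $\theta^{-1}(t)$ have no common right multiple. So by \eqref{eq:Wick}, $K_t$ is a quotient of $\KK(\bigoplus_{\theta(p)=t}X_p)$. The latter algebra is separable and Morita equivalent to an ideal of $A$. Hence $K_t$ is AF.

Every unit of $\PP$ has the form $\theta(h)$ with $h\in P^*$. Since $\clsp\, i(X_h)i(X_h)^*=i(A)$, we get $K_{t\theta(h)}=K_t$. So $K_t$ depends only on the ideal $t\PP$. By \eqref{eq:Wick}, $K_tK_{t'}\subseteq K_{t''}$ if $t\PP\cap t'\PP=t''\PP$, and $K_tK_{t'}=0$ if the intersection is empty.

Take a finite family of principal right ideals $t_1\PP,\dots,t_n\PP$ which is closed under non-empty intersections, listed so that smaller ideals come first. Inductively, $K_{t_1}+\dots+K_{t_j}$ is a $C^*$-algebra containing $K_{t_1}+\dots+K_{t_{j-1}}$ as an ideal, and the quotient is a quotient of $K_{t_j}$. So these sums are AF. They form a countable directed family with dense union in the core.
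\end{proof}

\begin{thm}[Quasidiagonality for quotients of $\NT(X)$]\label{thm:product systems}
Let $P$ be a right LCM semigroup with a controlled map into a right LCM subsemigroup of a countable amenable group. Let $X$ be a compactly aligned product system over $P$ with separable fibers and AF coefficient algebra. For every gauge-invariant ideal $I$, the algebra $\NT(X)/I$ is quasidiagonal if and only if it is stably finite.
\end{thm}
\begin{proof}
The ideal $I$ is the closed span of its homogeneous elements, so the expectation onto the core maps $I$ into itself. Hence $\NT(X)/I$ is topologically graded. Its unit fiber is a quotient of the core, which is AF by Lemma~\ref{lem:core}. Now apply Theorem~\ref{thm:graded}.
\end{proof}

\subsection{Examples}

\begin{ex}[Cuntz-Nica-Pimsner algebras and semigroup crossed products]
The relations defining the Cuntz-Nica-Pimsner algebra of Sims and Yeend \cite{SY} lie in the core. So Theorem~\ref{thm:product systems} applies to it when the coefficient algebra is AF and the quasi-lattice ordered group is amenable as a group. For $P=\N$ we recover the equivalence of stable finiteness and quasidiagonality from \cite{Sch1}. The theorem also applies to the gauge-invariant quotients of the Nica-Toeplitz crossed products of AF algebras by endomorphisms, and by transfer operators of finite type, from \cite[Section 3]{KL}. These are shown there to be Nica-Toeplitz algebras of compactly aligned product systems.
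\end{ex}

\begin{ex}[Higher-rank graphs]
The $C^*$-algebra of a countable finitely aligned $k$-graph $\Lambda$ is the Cuntz-Nica-Pimsner algebra of a product system over $\N^k$ with coefficients in $c_0(\Lambda^0)$, see \cite[Proposition 5.4]{SY}. Thus, for every $k$, $C^*(\Lambda)$ is quasidiagonal if and only if it is stably finite. For row-finite cofinal $k$-graphs without sources this was proved in \cite{CaHS}.

Let $k=2$ and let $\Lambda$ be row-finite without sources, with coordinate matrices $A_1,A_2$. Then $C^*(\Lambda)$ is stably isomorphic to $B\rtimes\Z^2$, where $B$ is the AF algebra of the skew product of $\Lambda$ by the degree map \cite{KuP}. The ordered group $K_0(B)$ is the inductive limit of copies of $\Z\Lambda^0$ under $A_1^t$ and $A_2^t$, and the generators of $\Z^2$ act by these matrices or their inverses. Consequently
$$
K_0(B)/H_B\cong\Z\Lambda^0\big/\big(\im(1-A_1^t)+\im(1-A_2^t)\big).
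$$
Every positive element of $K_0(B)$ is a translate of the image of a vector in $\N\Lambda^0$. As there are no sources, non-zero vectors in $\N\Lambda^0$ have non-zero image. Theorem~\ref{thm:Z2} therefore gives
$$
C^*(\Lambda)\text{ is quasidiagonal}\iff\big(\im(1-A_1^t)+\im(1-A_2^t)\big)\cap\N\Lambda^0=\{0\}.
$$
This is the condition of \cite{CaHS}, now without cofinality. In particular, stable finiteness of $C^*(\Lambda)$ depends only on the coordinate matrices and not on the factorization rules.
\end{ex}

\end{document}
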